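\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\sH{{\mathfrak H}} \def\sK{{\mathfrak K}} \def\sD{{\mathfrak D}}
\def\dR{{\mathbb R}} \def\dH{{\mathbb H}}
\def\cA{{\mathcal A}} \def\cC{{\mathcal C}} \def\cD{{\mathcal D}}
\def\cE{{\mathcal E}} \def\cM{{\mathcal M}} \def\cN{{\mathcal N}}
\def\cR{{\mathcal R}} \def\cU{{\mathcal U}} \def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}
\def\dist{\operatorname{dist}} \def\Im{\operatorname{Im}}
\def\op{{\rm op}} \def\ren{{\rm ren}}

\begin{document}

\title{On the Gross--Pitaevskii Limit of Unstable Singular Perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

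\begin{abstract}
For $N$ bosons with the formal Hamiltonian
$-\sum\Delta_j-\frac{\lambda}{N}\sum\delta(x_i-x_j)$ the dynamics of a
condensate is studied as $N\to\infty$, without any assumption of
stability. In $\dR^2$ the expression is realized by point interactions.
For every $\lambda\neq0$ the evolution is shown to follow the cubic
Schr\"odinger equation with coupling $\lambda$ up to the blow-up time,
and the wave function is approximated in norm. In $\dR^3$ the
expression is realized by a potential $N^2V(Nx)$ of arbitrary sign, and
the Gross--Pitaevskii equation is derived in the sense of convergence
in measure with respect to the particle mass. Negative scattering
lengths and bound states are allowed. Energy estimates are replaced by
spectral averaging over a one-parameter family of operators. In the
plane the average is then removed by scaling.
\end{abstract}

\maketitle

\section{Introduction}

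Let $H_0=-\sum_{j=1}^N\Delta_{x_j}$ act in the space $\sH_N$ of
symmetric square integrable functions of $N$ points of $\dR^d$,
$d=2,3$, and consider the formal expression
\begin{equation}\label{formal}
 H_0-\frac{\lambda}{N}\sum_{i<j}\delta(x_i-x_j),\qquad\lambda\in\dR .
\end{equation}
The perturbation is singular, so that $\lambda$ has no meaning until a
realization of \eqref{formal} is fixed. For perturbations of finite
rank, Hassi and Kuzhel \cite{HK} connect coefficients with realizations
by requiring the regularization to keep the symmetries of the formal
expression. They also show that for a point interaction in the plane no
regularization keeps the scaling symmetry. For \eqref{formal} physics
supplies another requirement. As $N\to\infty$, the state
$u_0^{\otimes N}$ should evolve into a condensate whose wave function
solves
\begin{equation}\label{nls}
 i\partial_tu=-\Delta u-\lambda|u|^2u,\qquad u(0)=u_0,
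\end{equation}
with the same $\lambda$. The question is whether the standard
realizations of \eqref{formal} meet this requirement.

For $d=2$ these realizations are the point interactions $H(\alpha)$ of
\cite{DFT,DR,GQT,GH}, taken with $\alpha=N/\lambda$. Each of them has a
two-particle bound state of energy $-e^{-8\pi\alpha}$. For $d=3$ contact
conditions lead to operators that are unbounded from below \cite{MF},
and one uses instead
\begin{equation}\label{HNs}
 H_{N,s}=sH_0+\sum_{i<j}V_N(x_i-x_j),\qquad V_N(x)=N^2V(Nx),
\end{equation}
where $1/(2s)$ is the mass. If $s=1$, then $\lambda=-8\pi a$, where $a$
is the scattering length of $V$, and \eqref{nls} is the
Gross--Pitaevskii equation.

For $V\geq0$ this equation was derived by Erd\H{o}s, Schlein, and Yau
\cite{ESY}; see also \cite{Pi,BOS}, the norm approximation in
\cite{COS}, and the planar case in \cite{JLP}. A small negative part
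that preserves stability is admitted in \cite{JP}. Attractive
interactions have been treated in the softer scaling
$N^{d\beta-1}V(N^\beta x)$: for small $\beta$ if $d=3$ \cite{Ch}, and
for $\beta<3/2$ if $d=2$ \cite{CH,NN,BDN}. The operator \eqref{HNs}
corresponds to $\beta=1$, and planar point interactions lie beyond
every finite $\beta$.

All the cited results for a singular scaling use a lower bound of order
$-N$ for the Hamiltonian. No such bound holds for \eqref{HNs} if $V$ has
a bound state, as the potentials of real atoms do. It also fails for
$H(N/\lambda)$ if $\lambda<0$, and if $\lambda$ is large and positive,
because the ground state energy grows exponentially with $N$
\cite{FS,LW}. In these cases the condensate is at best metastable. To
the author's knowledge, \eqref{nls} has not been derived for planar
point interactions, nor for \eqref{HNs} with a negative scattering
length or with bound states. These are the cases treated here. The
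approximating states are as follows.

\begin{definition}\label{def}
Let $\|u\|=1$ and let $\kappa$ be a symmetric Hilbert--Schmidt kernel
with $\kappa\bar u=0$ and $\|\kappa\|_\op<1$. Then $\Psi_N(u,\kappa)$
denotes the normalized $N$-particle component of
\[
 \exp\Big(\sqrt N\,a^*(u)+\tfrac12\iint\kappa(x,y)a_x^*a_y^*\,dx\,dy\Big)\Omega .
\]
If $u$ solves \eqref{nls} and $\kappa$ solves the $N$-independent
equation \eqref{ricc} of Bogoliubov theory with $\kappa(0)=0$, then
$\Psi_N(t)=\Psi_N(u(t),\kappa(t))$.
\end{definition}

The expected number of particles of $\Psi_N(t)$ outside $u(t)$ is
bounded in $N$. Put
$\dist(\psi,\psi')=\min_{|z|=1}\|\psi-z\psi'\|$. If
$\dist(\psi_N,\Psi_N(t))\to0$, then the $k$-particle density matrices of
$\psi_N$ converge in trace norm to
$|u(t)\rangle\langle u(t)|^{\otimes k}$.

Two results are proved. If $d=2$, then for every $\lambda\neq0$ and
every $t$ before the blow-up time of $u$
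\[
 \dist\big(e^{-itH(N/\lambda)}u_0^{\otimes N},\Psi_N(t)\big)\to0
\]
(Theorem \ref{main2}). If $d=3$ and $V$ is any bounded radial function
of compact support, then the corresponding statement for \eqref{HNs}
holds in the mean over intervals of length $o(1/N)$ around every $s$
outside a countable set (Theorem \ref{main3}). As a consequence, the
density matrices converge in measure with respect to $s$ (Corollary
\ref{measure}). Convergence for each individual $s$ is not proved.

The proofs use no information on the true solution except that its
norm is conserved. An explicit approximate solution is constructed whose
error is small only in a negative Sobolev norm, or is an error in the
boundary condition. Ordinarily an energy estimate is needed to
propagate such an error. Here the Hamiltonian is included in a monotone
family, and the required estimate is shown to hold on average over the
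family, however negative the spectrum may be (Section \ref{sec3}). For
planar point interactions this family is an orbit of the scaling group.
Thus the failure of homogeneity found in \cite{HK} is what allows the
average to be removed.

Several ingredients are known. Lemma \ref{avg} combines the spectral
averaging of \cite{SW,Ho,CoH} with the Plancherel argument of Kato
\cite{Ka}. The description of a condensate by its excitations comes from
\cite{LNS}; it is used here in a non-unitary form of the type introduced
by Dyson \cite{Dy}. Evolution equations for pair kernels are studied in
\cite{GM}. That cubic and quartic corrections are needed for a norm
approximation in $\dR^3$ is known from \cite{COS}.

In what follows $u_0$ is a normalized Schwartz function and $T$ is
smaller than the maximal existence time of $u$. Then $u$ is a smooth
function of $t\in[0,T]$ with values in the Schwartz space. The symbols
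$\Omega$, $\cN$, $a_x$, $a(f)$, $d\Gamma$ have their usual meaning in the
Fock space $\bigoplus_n\sH_n$, and $H_0$ is the negative Laplacian in any
number of variables. For a kernel $f$ of $k$ variables put
$a^*[f]=\frac1{k!}\int f\,a^*_{x_1}\cdots a^*_{x_k}$. Kernels of two
variables are identified with operators, and $\kappa_x=\kappa(x,\cdot)$.
Inner products are linear in the second argument.

\section{Preliminaries on point interactions in the plane}\label{sec2}

Let $d=2$, $n\geq2$, and $\sK_n=L_2(\dR^2)\otimes\sH_{n-2}$. Define
$(B\psi)(x)=2^{-1/2}a_xa_x\psi$, so that the sum in \eqref{formal} is
formally $B^*B$. In Fourier variables $B=B_\infty$, where
\[
 (B_\Lambda\psi)(\xi;p_3,\dots,p_n)=\frac1{2\pi}\binom n2^{1/2}
 \int_{|k|\leq\Lambda}\psi\Big(\frac\xi2+k,\frac\xi2-k,p_3,\dots,p_n\Big)dk .
\]
For $\mu\geq1$ put
\[
 h_\mu=\mu+\frac{\xi^2}2+\sum_{j\geq3}p_j^2,\quad h=h_1,\quad
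 \gamma_\mu=(H_0+\mu)^{-1}B^*,\quad c_\Lambda=\frac{\ln(2\Lambda^2)}{8\pi}.
\]
The next two lemmas are essentially contained in \cite{DFT,DR,GQT}.
Short proofs are included, since the precise form matters below.

\begin{lemma}\label{bounds}
Let $0\leq\sigma<1/2$. Then
\begin{equation}\label{gam}
 \|(H_0+\mu)^\sigma\gamma_\mu Z\|\leq C_\sigma n\|h_\mu^{\sigma-1/2}Z\|.
\end{equation}
For $Z\in\cD(\ln h)$ one has
\begin{equation}\label{weyl}
 \lim_{\Lambda\to\infty}(B_\Lambda\gamma_\mu Z-c_\Lambda Z)=M_\mu Z,
 \qquad M_\mu=O_\mu-\frac{\ln h_\mu}{8\pi},
\end{equation}
where $O_\mu=O_\mu^*$ and $\|h^\sigma O_\mu h^{-\sigma}\|\leq C_\sigma n^2$.
\end{lemma}

\begin{proof}
The function $B^*Z$ is $(2\pi)^{-1}\binom n2^{-1/2}$ times the sum over
$i<j$ of $Z(p_i+p_j;\dots)$. Since
$\int(2k^2+h_\mu)^{2\sigma-2}dk=C_\sigma h_\mu^{2\sigma-1}$, this gives
\eqref{gam}. In $B_\Lambda\gamma_\mu Z$ the pair $\{1,2\}$ contributes
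$(8\pi)^{-1}\ln(1+2\Lambda^2/h_\mu)Z$.

Consider another pair. If it meets $\{1,2\}$, fix the total momentum of
the three particles involved; otherwise fix the total momenta of the two
pairs. Fix also the remaining momenta. The contribution is then an
integral operator in $L_2(\dR^2)$ with a nonnegative kernel bounded by
$C/(h+h')$. Here $h\asymp p^2+c^2$ and $h'\asymp p'^2+c^2$, and $c$
depends only on the fixed variables. The kernel $(r/r')^\sigma/(r+r')$ is
bounded in $L_2(0,\infty)$ by Hilbert's inequality. This gives the bound
for $O_\mu$, and the limit follows by dominated convergence.
\end{proof}

Let $\sD$ be the set of vectors $\Psi=X+\gamma_\mu Z$ with $X\in H^2$ and
$Z\in\cD(\ln h)$. It does not depend on $\mu$. On $\sD$ define
\[
 \Gamma_0\Psi=Z,\quad
 \Gamma_1\Psi=\lim_{\Lambda\to\infty}(B_\Lambda\Psi-c_\Lambda Z)=BX+M_\mu Z,
 \quad \cA\Psi=H_0\Psi-B^*Z .
\]
Since $(\cA+\mu)\Psi=(H_0+\mu)X$, Green's identity holds:
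\begin{equation}\label{green}
 (\cA\Psi,\Psi')-(\Psi,\cA\Psi')
 =(\Gamma_1\Psi,\Gamma_0\Psi')-(\Gamma_0\Psi,\Gamma_1\Psi').
\end{equation}
The point interaction $H(\alpha)$, $\alpha\in\dR$, is the restriction of
$\cA$ to $\ker(\Gamma_1-\alpha\Gamma_0)$. For nonreal $z$ put
$\gamma(z)=(H_0-z)^{-1}B^*$ and $M(z)=\Gamma_1\gamma(z)$. The Weyl
function $M(z)$ differs from $M_1$ by a bounded operator. By
\eqref{green}, $M(z)^*=M(\bar z)$ and
$\Im M(z)=(\Im z)\gamma(z)^*\gamma(z)$.

\begin{lemma}\label{real}
The operator $H(\alpha)$ is self-adjoint, $\alpha-M(z)$ is boundedly
invertible, and
\begin{equation}\label{krein}
 \Gamma_0(H(\alpha)-z)^{-1}=(\alpha-M(z))^{-1}\gamma(\bar z)^* .
\end{equation}
If $D_\theta$ is the unitary dilation induced by
$x\mapsto e^{-4\pi\theta}x$, then
\begin{equation}\label{scal}
 H(\alpha+\theta)=e^{-8\pi\theta}D_\theta H(\alpha)D_\theta^* .
\end{equation}
\end{lemma}

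\begin{proof}
By \eqref{green}, $H(\alpha)$ is symmetric. For large $\mu$ one has
$\alpha-M_\mu\geq1$, and
$(H_0+\mu)^{-1}+\gamma_\mu(\alpha-M_\mu)^{-1}\gamma_\mu^*$ is a right
inverse of $H(\alpha)+\mu$. So $H(\alpha)$ is self-adjoint, and
$\alpha-M(z)$ is injective. Given $m$, let
$\Psi=\gamma_\mu(\alpha-M_\mu)^{-1}m$. Then
$\Psi-(H(\alpha)-z)^{-1}(\cA-z)\Psi$ has the form $\gamma(z)Z$ with
$(\alpha-M(z))Z=m$. Formula \eqref{krein} is the boundary condition for
a vector $(H_0-z)^{-1}\psi+\gamma(z)Z$. Finally, $D_\theta$ replaces
$\Lambda$ by $e^{4\pi\theta}\Lambda$ and hence $c_\Lambda$ by
$c_\Lambda+\theta$. This gives \eqref{scal}.
\end{proof}

\section{Averaging over a family of realizations}\label{sec3}

Let $H_\theta$, with $\theta$ in an interval $I$, be self-adjoint
operators in a Hilbert space $\sH$. Let $\Gamma$ map their domains
linearly into a Hilbert space $\sK$. Assume that for $\Im z=1$ and
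$\theta\in I$
\begin{equation}\label{hyp}
 \Gamma(H_\theta-\bar z)^{-1}=(L(z)^*+\theta)^{-1}\gamma(z)^*,
\end{equation}
where $\gamma(z):\sK\to\sH$ and the inverse are bounded, and
$L(z)+i\gamma(z)^*\gamma(z)$ is self-adjoint.

\begin{lemma}\label{avg}
For every $m\in L_2((0,t);\sK)$ there is a function $C_m\geq0$ with
$\int_IC_m(\theta)^2d\theta\leq\pi e^{2t+2}\|m\|^2$ such that
\[
 \Big|\int_0^t\big(m(\tau),\Gamma e^{-i\tau H_\theta}\psi\big)d\tau\Big|
 \leq C_m(\theta)\|\psi\|,\qquad\psi\in\cD(H_\theta).
\]
\end{lemma}

\begin{proof}
Fix $z$ and $v\in\sK$. The function $F(\theta)=(v,(L(z)+\theta)^{-1}v)$
is analytic for $\Im\theta<0$. It satisfies
$|F|\leq\|v\|^2/|\Im\theta|$ and
$\Im F\geq\|\gamma(z)(L(z)+\theta)^{-1}v\|^2$. Hence $F$ is the Stieltjes
transform of a positive measure of mass at most $\|v\|^2$. By Fatou's
lemma,
\begin{equation}\label{stat}
 \int_I\|\gamma(z)(L(z)+\theta)^{-1}v\|^2d\theta\leq\pi\|v\|^2 .
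\end{equation}

Let $\zeta$ be equal to $1$ on $(-\infty,t]$, equal to $0$ on
$[t+1,\infty)$, and linear in between. The function
$y(\tau)=e^\tau\zeta(\tau)e^{-i\tau H_\theta}\psi$ belongs to
$L_2(\dR;\cD(H_\theta))$. It satisfies $(i\partial_\tau-H_\theta-i)y=f$
with $\|f\|_{L_2}\leq e^{t+1}\|\psi\|$. The Fourier transform in $\tau$
gives $\hat y(E)=-(H_\theta-\bar z)^{-1}\hat f(E)$, where $z=E+i$.

Let $v(E)$ be the Fourier transform of $e^{-\tau}m(\tau)$, extended by
zero. By Plancherel's formula and \eqref{hyp}, the integral to be
estimated equals
\[
 -\int\big(\gamma(z)(L(z)+\theta)^{-1}v(E),\hat f(E)\big)\,dE .
\]
It remains to put
$C_m(\theta)^2=e^{2t+2}\int\|\gamma(z)(L(z)+\theta)^{-1}v(E)\|^2dE$ and to
use \eqref{stat}.
\end{proof}

\begin{corollary}\label{duh}
Let $\Psi\in C^1([0,T];\sH_N)$, $t\leq T$, and $\theta_0\leq1/2$. The
following estimates hold with a constant $C$ depending only on $T$.
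\begin{enumerate}
\def\labelenumi{\rm(\roman{enumi})}
\item Let $H-H_0$ be bounded and symmetric, $P=H_0+N$,
$\Psi\in C([0,T];H^2)$, and $r=(i\partial_t-H)\Psi$. Then
\[
 \int_{-\theta_0}^{\theta_0}\|e^{-it(H+\theta P)}\Psi(0)-\Psi(t)\|^2d\theta
 \leq C\sup_{[0,T]}\big(\|P^{-1/2}r\|^2+\theta_0^2\|P^{1/2}\Psi\|^2\big).
\]
\item Let $d=2$, let $\Psi$ take values in $\sD$, and let
$r=(i\partial_t-\cA)\Psi$, $m=\alpha\Gamma_0\Psi-\Gamma_1\Psi$, and
$\Gamma_0\Psi$ be continuous. Then
\[
 \int_{-\theta_0}^{\theta_0}\|e^{-itH(\alpha+\theta)}\Psi(0)-\Psi(t)\|^2d\theta
 \leq C\sup_{[0,T]}\big(\theta_0\|r\|^2+\|m\|^2+\theta_0^2\|\Gamma_0\Psi\|^2\big).
\]
\end{enumerate}
\end{corollary}

\begin{proof}
(i) The family $H_\theta=H+\theta P$ satisfies \eqref{hyp} with
$\Gamma=P^{1/2}$, $\gamma=P^{-1/2}$, and $L(z)=P^{-1/2}(H-z)P^{-1/2}$. For
$\psi(\tau)=e^{-i\tau H_\theta}\psi$ one has
\[
 i\partial_\tau(\Psi,\psi)=(\theta P^{1/2}\Psi-P^{-1/2}r,\Gamma\psi).
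\]
Integrate over $(0,t)$, apply Lemma \ref{avg} separately to
$P^{1/2}\Psi$ and $P^{-1/2}r$, and take the supremum over unit vectors
$\psi$.

(ii) By \eqref{krein}, the family $H(\alpha+\theta)$ satisfies
\eqref{hyp} with $\Gamma=\Gamma_0$ and $L(z)=\alpha-M(z)$. By
\eqref{green},
$i\partial_\tau(\Psi,\psi)=-(r,\psi)+(m+\theta\Gamma_0\Psi,\Gamma_0\psi)$.
The rest is as in (i).
\end{proof}

\section{Condensates and their excitations}\label{sec4}

In this section $d=2$ or $3$. Put
\[
 q=1-|u\rangle\langle u|,\quad Q=\bigoplus_nq^{\otimes n},\quad
 \nu=\frac\lambda2\int|u|^4,\quad
 \varphi_x=a_x-u(x)a(u)+\sqrt N\,u(x).
\]
A Fock vector $Y$ is said to be $O(\delta)$ if
$\|(\cN+1)^kY\|\leq C_k\delta$ for every $k$, uniformly in $t$. An operator
is $O(\delta)$ if its norm on the $n$-th level is at most
$C\delta(n+1)^C$. For instance, $a^*[f]=O(\|f\|_2)$.

\subsection{From excitations to $N$ particles}
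Let $\Pi_n$ be the projection onto $\sH_n$. For $k=0,1,2$ define
\[
 J_k=e^{-iN\int_0^t\nu}\sqrt{N!}\,N^{-k/2}\,\Pi_{N-k}\,e^{a^*(u)}N^{-\cN/2}Q,
 \qquad J=J_0 .
\]
On $Q\sH_n$, $n\leq N-k$, this is an isometry times
$(N!\,N^{-k-n}/(N-k-n)!)^{1/2}$, and higher levels are annihilated. The
factor is at most $1$ and tends to $1$. Different levels have orthogonal
images, so $\|J_k\|\leq1$. For fixed $N$ the maps $J_k$ are bounded in
all Sobolev spaces.

\begin{lemma}\label{J}
The following identities hold:
\begin{gather}
 a_xJ_k=J_{k+1}\varphi_x,\qquad
 a_x^*J_{k+1}=J_k\Big(a_x^*+\bar u(x)\frac{N-k-\cN}{\sqrt N}\Big),\label{J1}\\
 (i\partial_t-H_0)J=J(i\partial_t-H_0-\cV),\label{J2}
\end{gather}
where
\[
 \cV=\lambda\sqrt N a^*(|u|^2u)+\lambda\frac{N-\cN}{\sqrt N}a(q|u|^2u)
 +\nu(N-2\cN)-\lambda a^*(|u|^2u)a(u).
\]
Moreover,
\begin{equation}\label{J3}
 \|(H_0+N)^{\pm1/2}JY\|\leq C\|(H_0+N)^{\pm1/2}Y\| .
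\end{equation}
\end{lemma}

\begin{proof}
The first identity follows from $a_xe^{a^*(u)}=e^{a^*(u)}(a_x+u(x))$ and
$a_xQ=Q(a_x-u(x)a(u))$. For the second, split $a_x^*$ into
$\bar u(x)a^*(u)$ and its part orthogonal to $u$. Then use that
$a^*(u)\Pi_{m-1}e^{a^*(u)}=(m-n)\Pi_me^{a^*(u)}$ on $\sH_n$.

Let $H_u=-\Delta-\lambda|u|^2$. The propagator of $H_u$ transports $u$ and
$q$, whence
$(i\partial_t-d\Gamma(H_u))J=J(i\partial_t-d\Gamma(H_u)+N\nu)$. Writing
$H_0=d\Gamma(H_u)+\lambda\int|u|^2a_x^*a_x$ and using \eqref{J1}, one
obtains \eqref{J2}. Finally, $-\Delta\leq2q(-\Delta)q+C$ and
$q(-\Delta)q\leq-2\Delta+C$. These inequalities show that $J$ and $J^*$
are bounded in the norm $\|(H_0+N)^{1/2}\cdot\|$, which is \eqref{J3}.
\end{proof}

\subsection{Pair kernels}
Put $G(\kappa)=e^{a^*[\kappa]}\Omega$. It is well known that
$\|G(\kappa)\|^2=\det(1-\kappa\bar\kappa)^{-1/2}$ if $\|\kappa\|_\op<1$.
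Since $r^{\cN}G(\kappa)=G(r^2\kappa)$, the levels of $G(\kappa)$ decay
exponentially. Thus $G(\kappa)=O(1)$, and it depends smoothly on
$\kappa\in L_2$ in these norms. If $\kappa\bar u=0$, then
$a(u)G(\kappa)=0$, and $JG(\kappa)$ is a multiple of
$\Psi_N(u,\kappa)$ with norm at least $1$.

Let $K_0(x,y)=\lambda u(x)^2\delta(x-y)$, $K=(q\otimes q)K_0$, and
$A=H_u-\lambda q|u|^2q$. The equation for the pair kernel is
\begin{equation}\label{ricc}
 i\partial_t\kappa=A\kappa+\kappa\bar A-K-\kappa\bar K\kappa .
\end{equation}
Its singular part is given by
\[
 \kappa_0=(H_0+1)^{-1}K_0\quad(d=2),\qquad
 \kappa_0=\frac{\lambda\,\zeta(x-y)}{8\pi|x-y|}\,u(x)u(y)\quad(d=3),
\]
where $\zeta\in C_0^\infty(\dR^3)$ is radial and equal to $1$ on the unit
ball. In both cases $\kappa_0$ and $H_0\kappa_0-K_0$ are smooth functions
of $t$ with values in $L_2$. Also $(q\otimes q)\kappa_0-\kappa_0$ and
$K-K_0$ lie in $C^\infty([0,T];H^\infty)$.

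A symmetric kernel with $\kappa\bar u=0$ and $\|\kappa\|_\op<1$ will be
called \emph{admissible}. An admissible $\kappa(t)$ is called
\emph{regular} if $\kappa-\kappa_0\in C^1([0,T];L_2)\cap C([0,T];H^2)$,
and \emph{smooth} if $\kappa-\kappa_0\in C^\infty([0,T];H^\infty)$.

\begin{lemma}\label{ric}
For admissible $\kappa(0)\in L_2$ equation \eqref{ricc} has a unique mild
solution in $C([0,T];L_2)$. It is admissible and depends continuously on
$\kappa(0)$. It is regular if $\kappa(0)-\kappa_0(0)\in H^2$, and such
initial values are dense.
\end{lemma}

\begin{proof}
For $\rho=\kappa-\kappa_0$ the equation reads
$i\partial_t\rho=H_0\rho+F(t,\rho)$. Here $F$ is smooth in $t$ and is a
quadratic polynomial in $\rho\in L_2$. One has
$\|F\|_2\leq C(1+\|\rho\|_2)$ as long as $\|\kappa\|_\op\leq1$. Local
existence, continuous dependence, and regularity are standard
\cite[Section 6.1]{Pa}.

Let $\rho(0)\in H^2$ and put $\tilde A=A-\kappa\bar K$. Using $Au=H_uu$
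and $K\bar u=0$, one finds
\[
 i\partial_t(\kappa\bar u)=\tilde A\kappa\bar u,\qquad
 i\partial_t(1-\kappa\bar\kappa)
 =\tilde A(1-\kappa\bar\kappa)-(1-\kappa\bar\kappa)\tilde A^*,
\]
the second identity in the sense of forms on $H^2$. Hence
$\kappa\bar u=0$ and
$1-\kappa\bar\kappa=U(1-\kappa(0)\bar\kappa(0))U^*$, where $U$ is the
propagator of $\tilde A$. While $\|\kappa\|_\op\leq1$, one has
$\|U^{-1}\|\leq e^{Ct}$. So $\|\kappa\|_\op$ stays away from $1$, and the
solution extends to $[0,T]$. The kernels $(q\otimes q)(\kappa_0(0)+\rho)$
with $\rho\in H^2$ give a dense set of initial values. The general case
follows by approximation.
\end{proof}

For a regular kernel let $\kappa_\ren=\Gamma_1\kappa$ if $d=2$, and
$\kappa_\ren(x)=(\kappa-\kappa_0)(x,x)$ if $d=3$. Define
\[
 e(t)=\nu-\frac\lambda2\int\bar u^2\kappa_\ren,\qquad c(t)=e^{-i\int_0^te},
\]
and, with $G=G(\kappa)$,
\begin{equation}\label{bog}
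 \dH G=\big(a^*[H_0\kappa-K_0-\kappa\bar K_0\kappa]
 -2\lambda\,d\Gamma(|u|^2)+e\big)G .
\end{equation}
Then $Q(i\partial_t-\dH)(cG)=c\,a^*[D]G$, where
\[
 D=(q\otimes q)\big(i\partial_t\kappa-H_0\kappa+K_0+\kappa\bar K_0\kappa
 +2\lambda(|u(x)|^2+|u(y)|^2)\kappa\big).
\]
For a regular solution of \eqref{ricc}, $D=0$. Mollify $\kappa-\kappa_0$
in all variables and apply $q\otimes q$ to the resulting kernel. This
approximates a regular solution by smooth kernels, the difference tending
to zero in $C^1(L_2)\cap C(H^2)$. Along the approximation $D\to0$ in
$C(L_2)$, the functions $c$ converge uniformly, and
$\sup_x\|\kappa_x\|_2$ stays bounded.

It is enough to prove the theorems for regular solutions. Indeed, let
$\kappa$ be one, and put $\Psi^0=cJG(\kappa)$. Since
$J\Omega=u_0^{\otimes N}$ at $t=0$, Lemma \ref{ric} gives for every
unitary operator $U$ in $\sH_N$
\begin{equation}\label{reduce}
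 \dist(Uu_0^{\otimes N},\Psi_N(t))\leq2\|U\Psi^0(0)-\Psi^0(t)\|+\varepsilon(\kappa).
\end{equation}
Here $\varepsilon(\kappa)$ does not depend on $N$, $t$, or $U$, and it
tends to zero with $\|\kappa(0)\|_2$.

\section{Point interactions in $\dR^2$ and scaling transformations}\label{sec5}

Let $d=2$, $\lambda\neq0$, $\alpha=N/\lambda$, and $g=1/\alpha$. Fix a
regular solution $\kappa$ and the corresponding $\Psi^0$.

\begin{lemma}\label{app2}
For every $\delta>0$ and all large $N$ there is a function $\Psi$ as in
Corollary \ref{duh}(ii) such that, on $[0,T]$,
\[
 \|\Psi-\Psi^0\|\leq\delta,\quad\|(i\partial_t-\cA)\Psi\|\leq\delta,\quad
 \|\alpha\Gamma_0\Psi-\Gamma_1\Psi\|\leq\delta/N,\quad\|\Gamma_0\Psi\|\leq C .
\]
\end{lemma}

\begin{proof}
The operators of Section \ref{sec2} are applied to Fock vectors level by
level. Put
\begin{gather*}
 (\cC Y)(x)=2^{-1/2}(\varphi_x^2-a_x^2)Y,\\
 \cC^\dagger Z=2^{-1/2}\int\Big(2\bar u(x)a_x^*\frac{N-1-\cN}{\sqrt N}
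 +\bar u(x)^2\frac{(N-\cN)(N-1-\cN)}{N}\Big)Z(x)\,dx .
\end{gather*}
Both operators are $O(N)$. By \eqref{J1}, $BJ=J_2(B+\cC)$ and
$B^*J_2=J(B^*+\cC^\dagger)$. With $B_\Lambda$ in place of $B$ the first
identity holds with an operator that converges strongly to $\cC$, since
each of its terms contains a factor $u$.

Let the levels of $Y$ lie in $\sD$, let those of $\Gamma_0Y$ lie in
$\cD(h^\sigma)$ for some $\sigma>0$, and let $Y$ be $C^1$ in $t$. The
identities above and \eqref{J2} show that $JY\in\sD$,
$\Gamma_0JY=J_2\Gamma_0Y$, and
\begin{equation}\label{transfer}
 \alpha\Gamma_0JY-\Gamma_1JY=\alpha J_2\cM Y,\qquad
 (i\partial_t-\cA)JY=J(\cR Y+\cC^\dagger\cM Y),
\end{equation}
where
\begin{gather*}
 \cM Y=\Gamma_0Y-g(\Gamma_1Y+\cC Y),\\
 \cR Y=i\partial_tY-\cA Y-\cW Y+g\cC^\dagger\Gamma_1Y,\qquad
 \cW=\cV-g\cC^\dagger\cC .
\end{gather*}
When $g\cC^\dagger\cC$ is multiplied out, its terms of orders $N$ and
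$\sqrt N$ cancel those of $\cV$. One obtains
\begin{equation}\label{W}
\begin{gathered}
 \cW=\nu-2\lambda\,d\Gamma(|u|^2)+\cW'a(u)+O(N^{-1/2}),\qquad\cW'=O(1),\\
 g\cC=\frac{\lambda}{\sqrt2}u^2+O(N^{-1/2}),\qquad
 g\cC^\dagger Z=\frac\lambda{\sqrt2}\int\bar u^2Z+O(N^{-1/2})Z .
\end{gathered}
\end{equation}
Since $u$ is smooth, the expansion of $g\cC$ holds also in Sobolev norms
of order at most one, and after differentiation in $t$. Write
$Z=O_\sigma(\delta')$ if $h^\sigma Z$ and $h^\sigma\partial_tZ$ are
$O(\delta')$.

Replace $\kappa$ by a smooth approximation with small $D$, and put
$Y_0=cG(\kappa)$. Then
\[
 \Gamma_0Y_0=2^{-1/2}\lambda u^2Y_0,\qquad \cA Y_0=a^*[H_0\kappa-K_0]Y_0 .
\]
Let $\sigma<1/2$. The kernel $\kappa$ is a smooth function of $t$ in
$H^{2\sigma}$, and $H_0^\sigma\leq d\Gamma((-\Delta)^\sigma)$. Hence
$H_0^\sigma Y_0$ and its time derivative are $O(1)$, and
$\Gamma_0Y_0=O_\sigma(1)$. Furthermore,
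$\Gamma_1Y_0=\gamma_1^*(\cA+1)Y_0+M_1\Gamma_0Y_0=O_{1/4}(1)$ by Lemma
\ref{bounds}. Therefore
\[
 m_0:=\cM Y_0=O_{1/4}(N^{-1/2}).
\]
From $a_xa_yG=(\kappa(x,y)+a^*(\kappa_x)a^*(\kappa_y))G$ it follows that
\[
 \frac\lambda{\sqrt2}\int\bar u^2\,\Gamma_1Y_0
 =\Big(\frac\lambda2\int\bar u^2\kappa_\ren+a^*[\kappa\bar K_0\kappa]\Big)Y_0 .
\]
Comparison with \eqref{bog} and \eqref{W} gives
$Q\cR Y_0=c\,a^*[D]G+O(N^{-1/2})$.

The error in the boundary condition is now reduced by iteration. Let
$\mu=N^{1/2}$ and define
\[
 Y_{j+1}=-\gamma_\mu m_j,\qquad
 m_{j+1}=m_j+\cM Y_{j+1}=gM_\mu m_j+g\cC\gamma_\mu m_j .
\]
Assume that $m_j=O_\sigma(\delta_j)$ with $0<\sigma\leq1/4$. By Lemma
\ref{bounds}, $gM_\mu m_j=O_{\sigma'}(\delta_jN^{-1}\ln N)$ for every
$\sigma'<\sigma$, and
$g\cC\gamma_\mu m_j=O_\sigma(\delta_j\mu^{-1/4})$. Thus
$m_j=O_{\sigma_j}(N^{-1/2-j/8})$ with $\sigma_j=1/4-j/100$ for $j\leq16$.
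Since $\cA Y_{j+1}=-\mu Y_{j+1}$ and $\Gamma_1Y_{j+1}=-M_\mu m_j$, one also
has
\[
 Y_{j+1}=O(N^{-3/4}),\qquad
 \cR Y_{j+1}=O(\delta_j(\mu^{1/2}+\ln N))=O(N^{-1/4}).
\]
The sum $Y=Y_0+\dots+Y_{16}$ satisfies $\cM Y=m_{16}=O(N^{-5/2})$. By
\eqref{transfer} and $J=JQ$, the function $\Psi=JY$ has the required
properties.
\end{proof}

\begin{theorem}\label{main2}
Let $d=2$ and $\lambda\neq0$. Let $T$ be smaller than the maximal
existence time of the solution of \eqref{nls}. Then
\[
 \lim_{N\to\infty}\ \sup_{0\leq t\leq T}
 \dist\big(e^{-itH(N/\lambda)}u_0^{\otimes N},\Psi_N(t)\big)=0 .
\]
\end{theorem}

\begin{proof}
Take $\theta_0=N^{-2}$. By Lemma \ref{app2} and Corollary \ref{duh}(ii),
the mean of
\[
 \|e^{-itH(\alpha+\theta)}\Psi^0(0)-\Psi^0(t)\|^2
\]
over $|\theta|\leq\theta_0$ tends to zero, uniformly in $t$.

Next, $\|D_\theta\Psi^0-\Psi^0\|\to0$ uniformly for these $\theta$.
Indeed, $D_\theta J=J'D_\theta$, where $J'$ is built from $D_\theta u$.
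Since $\|D_\theta u-u\|\leq CN^{-2}$, there is a unitary $O$ with
$Ou=D_\theta u$ and $\|O-1\|\leq CN^{-2}$. The map $J'$ is obtained from
$J$ by conjugation with tensor powers of $O$ of order at most $N$. Hence
$\|J'-J\|\leq C/N$. Also $D_\theta\to1$ uniformly on the compact set
formed by the vectors $G(\kappa(t))$.

Let $\varepsilon>0$, $0<t\leq T$, and
$I=[te^{-8\pi\theta_0},te^{8\pi\theta_0}]$. By \eqref{scal} and the last
two paragraphs, for large $N$ the set
\[
 E=\{\tau\in I:\ \|e^{-i\tau H(\alpha)}\Psi^0(0)-\Psi^0(t)\|\leq\varepsilon\}
\]
has measure at least $0.9|I|$. Choose $\tau_1\in E$ with
$|t-\tau_1|\leq|I|/4$. Then $E$ meets its translate by $t-\tau_1$, so that
$t=\tau_1+\tau_2-\tau_3$ with all $\tau_j\in E$. The group property gives
$\|e^{-itH(\alpha)}\Psi^0(0)-\Psi^0(t)\|\leq3\varepsilon$. Now use
\eqref{reduce} and let $\kappa(0)\to0$.
\end{proof}

\begin{remark}
For $\lambda<0$ equation \eqref{nls} is defocusing and $T$ is arbitrary,
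although two particles can bind with energy $-e^{8\pi N/|\lambda|}$. For
$\lambda>0$ there is no restriction on the size of $\lambda$. In both
cases \eqref{nls} is scale invariant, while by \eqref{scal} no operator
$H(\alpha)$ is homogeneous in the sense of \cite{HK}.
\end{remark}

\section{Short-range perturbations of arbitrary sign in $\dR^3$}\label{sec6}

Let $d=3$, and let $V$ be real, bounded, radial, and supported in
$|x|\leq R$. Translation invariant functions of three points $x,y,z$ are
regarded as functions on $\dR^6$. The sign $\sum$ without an index
denotes the sum over the cyclic permutations of $x,y,z$, and
$V_{xy}=V(x-y)$, with similar notation for other functions.

A number $s>0$ is called \emph{exceptional} if $-2s\Delta+V$ has a
nonzero null vector in $\dot H^1(\dR^3)$, or if $sH_0+\sum V_{xy}$ has one
in $\dot H^1(\dR^6)$. By Hardy's inequality the potentials define bounded
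self-adjoint operators in these separable spaces. So the exceptional
numbers form a countable set. The first operator is compact, and hence
the numbers of the first kind can accumulate only at $0$.

If $s$ is not of the first kind, there is a unique $\omega\in\dot H^1$ with
$(-2s\Delta+V)(1-\omega)=0$. It is radial and of class $C^1$, and it
equals $a_s/|x|$ for $|x|\geq R$. The scattering length $a_s$ is
continuous in $s$. Let $u_s$ be the solution of
\begin{equation}\label{gp}
 i\partial_tu=-s\Delta u+8\pi s\,a_s|u|^2u,\qquad u(0)=u_0,
\end{equation}
and let $T_s$ be its maximal existence time. This is \eqref{nls} with
$\lambda=-8\pi a_s$ at the time $st$. The corresponding vector
$\Psi_N(st)$ is denoted by $\Psi_{N,s}(t)$.

\subsection{An approximate solution}
Assume that $s=1$ is not exceptional. Put $H=H_{N,1}$, $P=H_0+N$, and
$\lambda=-8\pi a_1=-\int V(1-\omega)$. Fix a regular solution $\kappa$ and
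the corresponding $\Psi^0$.

\begin{lemma}\label{app3}
There is a constant $C$ with the following property. For every
$\delta>0$ and all large $N$ there is a function $\Psi$ as in Corollary
\ref{duh}(i) such that, on $[0,T]$,
\[
 \|\Psi-\Psi^0\|\leq C\delta,\qquad
 N^{1/2}\|P^{-1/2}(i\partial_t-H)\Psi\|\leq C\delta,\qquad
 \|P^{1/2}\Psi\|^2\leq CN .
\]
\end{lemma}

\begin{proof}
Replace $\kappa$ by a smooth approximation for which $\|D\|_2$ and the
change of $cG(\kappa)$ are at most $\delta$. The construction depends on a
small length $\ell$. A quantity is called \emph{negligible} if it tends to
zero, uniformly in $t$, when first $N\to\infty$ and then $\ell\to0$.
Constants in $O(\cdot)$ may depend on $\ell$ and $\delta$. Constants $C$ do
not, provided $N$ is large.

\emph{Step 1. Two and three particles.} Put
\[
 f_N(x)=1-\omega(Nx),\quad W_N=NV_Nf_N,\quad w(x)=N\omega(Nx)\zeta(x/\ell).
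\]
Then $W_N$ is $-\lambda$ times an even approximate identity if
$\lambda\neq0$; in any case it has bounded $L_1$-norm, integral $-\lambda$,
and support in $|x|\leq R/N$. On this ball $w=N(1-f_N)$. One has
$-2\Delta w=W_N-W^\ell$, where $W^\ell\in C_0^\infty$ does not depend on
$N$. Also $|w|\leq C(|x|+1/N)^{-1}$ and $|\nabla w|\leq C(|x|+1/N)^{-2}$,
whence
\[
 \|w\|_2^2+\||x|\nabla w\|_2^2\leq C\ell,\qquad\|\nabla w\|_2^2\leq CN .
\]

On $\dR^6$ define
\[
 \chi_N'=2N^{-2}H_0^{-1}\sum\nabla w(x-y)\cdot\nabla w(x-z).
\]
For $1<\sigma<3$ the Green function of $H_0$ is bounded by
$C|y-x|^{-\sigma}|z-x|^{\sigma-4}$. Each term of $\chi_N'$ is therefore
bounded by a product of two Riesz potentials of $|\nabla w|$ in $\dR^3$.
The choice $\sigma=2$ gives $\|\chi_N'\|_2\leq C\ell N^{-2}$. The choices
$\sigma=9/8$ and $\sigma=23/8$ give
\[
 |\chi_N'|\leq C\big(1+N|y-x|+N|z-x|\big)^{-15/8}.
\]
By dominated convergence, $\chi_N'(\cdot/N)$ converges pointwise to a
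function $\chi'$ independent of $\ell$. Hardy's inequality gives
\[
 \|\nabla\chi_N'\|_2\leq CN^{-2}\||x|\nabla w\|_2\|\nabla w\|_2
 \leq C\ell^{1/2}N^{-3/2}.
\]

Each term of $\eta_0=\sum V_{xy}(\omega_{xz}\omega_{yz}+\chi')$ is square
integrable and is supported in a tube such as $|x-y|\leq R$. By Hardy's
inequality $\eta_0\in\dot H^{-1}(\dR^6)$. The operator
$H_3=H_0+\sum V_{xy}$ from $\dot H^1$ to $\dot H^{-1}$ is bounded, symmetric,
and injective, so its range is dense. Choose a symmetric
$\chi''\in C_0^\infty(\dR^6)$ with
$\|\eta_0+H_3\chi''\|_{\dot H^{-1}}\leq\delta$. Put
\[
 \chi_N=\chi_N'+\chi''(N\cdot),\quad
 F=N^{-2}\sum w_{xy}w_{xz}+\chi_N,\quad
 E=N^{-2}w_{xz}w_{yz}+\chi_N .
\]
The preceding bounds show that
\begin{gather}
 N^2\|F\|_2+N^{3/2}\|\nabla F\|_2\ \text{ is negligible},\label{F1}\\
 |E|=O(1)\,(1+N|z-x|)^{-15/8}\quad\text{for }|x-y|\leq R/N.\label{F2}
\end{gather}
Let $\tilde E=E-N^{-1}f_N(x-y)(w_{xz}+w_{yz})$. Then
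$\tilde E=F-N^{-1}(w_{xz}+w_{yz})$ on the support of $V_N(x-y)$. The
product rule and the definition of $\chi_N'$ give
\begin{equation}\label{F3}
 H_0F+\sum V_N(x-y)\tilde E=\eta_N-N^{-2}\sum W^\ell_{xy}(w_{xz}+w_{yz}),
\end{equation}
where $\eta_N=H_0[\chi''(N\cdot)]+\sum V_N(x-y)E$. After rescaling, the
terms of $\eta_N$ converge in $L_2$ to those of $\eta_0+H_3\chi''$. Hence
\begin{equation}\label{F4}
 \limsup_{N\to\infty}N^2\|\eta_N\|_{\dot H^{-1}(\dR^6)}\leq\delta .
\end{equation}

\emph{Step 2. The ansatz.} Let $w_\infty(x)=a_1\zeta(x/\ell)/|x|$. Define
$\kappa_N$ and $\rho$ by
\[
 \kappa_N=(q\otimes q)\big(\kappa+(w_\infty-w)_{xy}\,u\otimes u\big)
 =-w_{xy}\,u\otimes u+\rho .
\]
As $N\to\infty$, $\rho$ converges in $C^\infty([0,T];H^\infty)$ to a kernel
with diagonal value $\kappa_\ren$. One has
$\|\rho\|_2+\sup_x\|\rho_x\|_2\leq C$, and $\kappa_N\to\kappa$ in $C^1(L_2)$.
Since $(\nabla_x-\nabla_y)(u\otimes u)$ vanishes on the diagonal, dominated
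convergence gives
\begin{equation}\label{k1}
 H_0\kappa_N+W_N(x-y)\,u\otimes u\to H_0\kappa-K_0\quad\text{in }C(L_2).
\end{equation}
Put $G=G(\kappa_N)$ and
\begin{gather*}
 \Theta(x,y)=\rho(x,y)+\sqrt N\big(u(x)a^*(\rho_y)+u(y)a^*(\rho_x)\big)
 +a^*(\rho_x)a^*(\rho_y),\\
 S'=-\frac1{2N}\iint w_{xy}\,a_x^*a_y^*\,\Theta(x,y),\qquad
 S''=N^{3/2}a^*[Fu^{\otimes3}],\\
 S=S'+S'',\qquad Y=(1+S)G,\qquad\Psi=cJY .
\end{gather*}
Let $\|S\|$ denote the sum of the $L_2$-norms of the kernels of $S$. By
Step 1, $\sqrt N\|S\|$ is negligible, $\partial_tS=O(N^{-1/2})$, and the
kernels of $S$ have $H^1$-norm $O(1)$. Together with
$\|\nabla\kappa_N\|_2^2\leq CN$ and \eqref{J3}, this proves the first and the
third estimate of the lemma.

By Lemma \ref{J},
\[
 (i\partial_t-H)JY=J\big(i\partial_tY-H_0Y-\cV Y-(\cU_2+\cU_1+\cU_0)\Phi\big),
\]
where $\Phi(x,y)=\varphi_x\varphi_yY$ and
\begin{align*}
 \cU_2\Phi&=\frac12\iint V_N(x-y)\,a_x^*a_y^*\,\Phi(x,y),\\
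 \cU_1\Phi&=\frac1{\sqrt N}\iint V_N(x-y)\,\bar u(y)\,a_x^*(N-1-\cN)\,\Phi(x,y),\\
 \cU_0\Phi&=\frac1{2N}\iint V_N(x-y)\,\bar u(x)\bar u(y)(N-\cN)(N-1-\cN)\,\Phi(x,y).
\end{align*}
Introduce the norms
\[
 \|r\|_-=\sqrt N\|(H_0+N)^{-1/2}r\|\leq\|r\|,\quad
 |\Phi|^2=N\iint|V_N(x-y)|\,\|(\cN+1)^2\Phi\|^2 .
\]
The sign $\approx$ means equality up to a term that is negligible in the
relevant one of these norms. Hardy's inequality in $x-y$ with
$|x|^2V_N^2\leq C|V_N|$, and the Schwarz inequality with
$\|V_N\|_1\leq C/N$, give
\begin{equation}\label{U}
 \|\cU_2\Phi\|_-\leq C|\Phi|,\qquad\|\cU_1\Phi\|\leq CN^{-1/2}|\Phi|,\qquad
 \|\cU_0\Phi\|\leq C|\Phi| .
\end{equation}
So negligible terms of $\Phi$ can be dropped.

\emph{Step 3. The amplitude $\Phi$.} Let
$\beta_x=\sqrt Nu(x)+a^*((\kappa_N)_x)$, $S_x=[a_x,S]$, and
$S_{xy}=[a_x,S_y]$. Since $a(u)G=0$, the terms of $\Phi$ that contain
$a(u)$ have norm at most $C\sqrt N\|S\|$. The other terms are
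\[
 \big((\beta_x\beta_y+\kappa_N(x,y))(1+S)+\beta_xS_y+\beta_yS_x+S_{xy}\big)G .
\]
On the support of $V_N(x-y)$ the leading part of
$\beta_x\beta_y+\kappa_N(x,y)$ is $Nf_Nu(x)u(y)$. The product of the rest
with $SG$ is negligible, because $\sqrt N\|S\|$ is. The same holds for
$\beta_xS_yG$ and $\beta_yS_xG$.

In $a^*((\kappa_N)_x)a^*((\kappa_N)_y)$ the kernel $\kappa_N$ may be replaced
by $\rho$ at the cost $C\ell^{1/2}$. One has
$S'_{xy}=-N^{-1}w_{xy}\Theta+O(N^{-1/2})$, because in every other term
$a_x$ or $a_y$ is contracted with the smooth kernel $\rho$, and $w$ remains
under an $L_2$-norm. Finally,
$S''_{xy}=N^{3/2}u(x)u(y)\int Fu(z)a_z^*dz$. Adding these contributions
yields
\begin{equation}\label{Phi1}
 \Phi\approx f_N\big(Nu(x)u(y)Y+\Theta G\big)
 +N^{3/2}u(x)u(y)\int\tilde E\,u(z)a_z^*\,dz\ G .
\end{equation}
Since $a_xG=a^*((\kappa_N)_x)G$, this can also be written as
\begin{equation}\label{Phi2}
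\begin{split}
 \Phi\approx{}&f_N\Big(Nu(x)u(y)Y+\sqrt N\big(u(x)a_y+u(y)a_x\big)G\\
 &\qquad+\big(\rho(x,y)+a^*(\rho_x)a^*(\rho_y)\big)G\Big)+\cE,
\end{split}
\end{equation}
where $\cE=N^{3/2}u(x)u(y)\int Eu(z)a_z^*dz\,G$.

\emph{Step 4. The terms $H_0$ and $\cU_2$.} By \eqref{Phi1},
\begin{align*}
 H_0Y+\cU_2\Phi\approx{}&(1+S)\,a^*[H_0\kappa_N+W_N\,u\otimes u]\,G\\
 &+\Big([H_0,S']+\frac1{2N}\iint W_N(x-y)\,a_x^*a_y^*\,\Theta\Big)G\\
 &+N^{3/2}a^*\Big[H_0(Fu^{\otimes3})+u^{\otimes3}\sum V_N(x-y)\tilde E\Big]G .
\end{align*}
The first line is handled by \eqref{k1}. In the second line $W_N$ cancels
against $-2\Delta w$. What remains is $N^{-1}$ times terms with the
kernels $W^\ell\Theta$, $wH_0\Theta$, and
$\nabla w\cdot(\nabla_x-\nabla_y)\Theta$. All of them are $O(\sqrt N)$. For
the last one this holds because $\Theta$ is smooth and symmetric in $x,y$,
and $\||x|\nabla w\|_2\leq C$. So the second line is $O(N^{-1/2})$.

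In the third line the terms with derivatives of $u$ are negligible by
\eqref{F1}. By \eqref{F3} the rest is
$r_3+O(N^{-1/2})$, where $r_3=N^{3/2}a^*[\eta_Nu^{\otimes3}]G$. To estimate
$r_3$, pair $\eta_Nu^{\otimes3}$ with a function of class $H^1(\dR^9)$ and
integrate over $y,z$ at fixed $x$. This gives
$\|(H_0+1)^{-1/2}(\eta_Nu^{\otimes3})\|\leq C\|\eta_N\|_{\dot H^{-1}}$. Thus
\eqref{F4} implies $\|r_3\|_-\leq C\delta$, and
\begin{equation}\label{cre}
 H_0Y+\cU_2\Phi\approx a^*[H_0\kappa-K_0]G+r_3 .
\end{equation}

\emph{Step 5. The terms $\cU_1$, $\cU_0$, and $\cV$.} Now \eqref{Phi2} is
used. By \eqref{F2}, $|\cE|=O(1)$, so $\cU_1\cE$ is negligible by
\eqref{U}. The vector $\cU_0\cE$ is obtained from $G$ by creating one
particle, with a wave function bounded by
\[
 O(N^{3/2})\,|u(z)|\int|u(x)|\,(1+N|z-x|)^{-15/8}dx=O(N^{-3/8})\,|u(z)| .
\]
So $\cU_0\cE$ is negligible too.

In the remaining terms $V_Nf_N=W_N/N$. Since $W_N$ is even,
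$W_N*|u|^2=-\lambda|u|^2+O(N^{-2})$ uniformly, and convolution with $W_N$
converges strongly to $-\lambda$. Also $\kappa_N\to\kappa$ in $L_2$ and
$\|\rho-\kappa_N\|_2\leq C\ell^{1/2}$. It follows that
\begin{align*}
 \cU_1\Phi&\approx-\lambda\sqrt N\,a^*(|u|^2u)Y-2\lambda\,d\Gamma(|u|^2)G,\\
 \cU_0\Phi&\approx-\nu(N-2\cN-1)Y-\lambda\sqrt N\,a(|u|^2u)G\\
 &\qquad-\Big(\frac\lambda2\int\bar u^2\kappa_\ren+a^*[\kappa\bar K_0\kappa]\Big)G .
\end{align*}
Since $a(u)G=0$ and $\sqrt N\,SG$ is negligible,
\[
 \cV Y\approx\lambda\sqrt N\,a^*(|u|^2u)Y+\lambda\sqrt N\,a(|u|^2u)G+\nu(N-2\cN)Y .
\]
The terms of orders $N$ and $\sqrt N$ cancel. Adding \eqref{cre} and
comparing with \eqref{bog}, one obtains
\[
 H_0Y+\cV Y+(\cU_2+\cU_1+\cU_0)\Phi\approx\dH G(\kappa)+r_3 .
\]
Moreover, $\partial_tY\approx\partial_tG(\kappa)$. Hence
$(i\partial_t-H)\Psi=cJ(a^*[D]G(\kappa)-r_3+r')$, where $\|r'\|_-$ is
negligible. For small $\ell$ the second estimate of the lemma now follows
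from \eqref{J3}.
\end{proof}

\subsection{The Gross--Pitaevskii equation}

\begin{theorem}\label{main3}
Let $V$ be real, bounded, radial, and compactly supported. Let $s>0$ be
not exceptional, and let $0\leq t<T_s$. Then
\[
 \lim_{\eta\to0}\ \limsup_{N\to\infty}\ \frac N{2\eta}
 \int_{|s'-s|\leq\eta/N}
 \dist\big(e^{-itH_{N,s'}}u_0^{\otimes N},\Psi_{N,s}(t)\big)^2ds'=0 .
\]
\end{theorem}

\begin{proof}
After $V$ is replaced by $V/s$ and $t$ by $st$, one may assume that $s=1$.
Then $H+\theta P=H_{N,1+\theta}+\theta N$, and the constant $\theta N$ only
changes a phase. Apply Corollary \ref{duh}(i) with $\theta_0=\eta/N$ to the
function of Lemma \ref{app3}. For large $N$ the mean of
$\|e^{-it(H+\theta P)}\Psi^0(0)-\Psi^0(t)\|^2$ over $|\theta|\leq\theta_0$ is
at most
\[
 C\Big(\delta^2+\frac{\delta^2}{\eta}+\eta\Big).
\]
Use \eqref{reduce}, and let first $\delta\to0$, then $\eta\to0$, and
finally $\kappa(0)\to0$.
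\end{proof}

In particular, there are numbers $s_N=s+o(1/N)$ along which the norm
approximation holds at time $t$ without averaging.

\begin{corollary}\label{measure}
Let $\varrho^{(k)}_{N,s}(t)$ be the $k$-particle density matrix of
$e^{-itH_{N,s}}u_0^{\otimes N}$. Let $I\subset(0,\infty)$ be a compact set
on which $a_s$ is defined and $t<T_s$. Then
\[
 \lim_{N\to\infty}\int_I\operatorname{Tr}
 \Big|\varrho^{(k)}_{N,s}(t)-|u_s(t)\rangle\langle u_s(t)|^{\otimes k}\Big|\,ds=0 .
\]
\end{corollary}

\begin{proof}
Denote the integrand by $d_N(s)$, so that $d_N\leq2$. The solution of
\eqref{gp} depends continuously on $s$. Hence the assumptions hold on a
compact neighborhood $I'$ of $I$. Let $\bar d_{N,\eta}(s)$ be the mean of
$d_N$ over $[s-\eta/N,s+\eta/N]$. For large $N$,
$\int_Id_N\leq\int_{I'}\bar d_{N,\eta}$. By Theorem \ref{main3},
$\limsup_N\bar d_{N,\eta}(s)\to0$ as $\eta\to0$ for all but countably many
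$s\in I'$. Fatou's lemma and dominated convergence complete the proof.
\end{proof}

\begin{example}
Let $V=-1$ on the unit ball and $V=0$ outside it. Then
$a_s=1-k^{-1}\tan k$, where $k=(2s)^{-1/2}$. For $k<\pi/2$ the scattering
length is negative, and Corollary \ref{measure} gives the focusing
equation \eqref{gp} up to its blow-up time. For $k$ slightly larger than
$\pi/2$ the scattering length is positive. The corollary then gives the
defocusing equation for all times, although the lower bound of $H_{N,s}$
is at most of order $-N^4$.
\end{example}

\begin{remark}
In $\dR^3$ a dilation changes the range of $V_N$, so there is no analog of
\eqref{scal}. It remains open whether the limit holds for each fixed $s$
that is not exceptional.
\end{remark}

\end{document}
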